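# A counterexample to the Liouville theorem for stationary Navier-Stokes equations with sublinear growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** An entire solution of the Stokes system that grows more slowly than $|x|$ is constant. We show that this fails for the stationary Navier-Stokes equations. We construct a smooth nonconstant solution, with no force, such that $|\vec U(x)|\le C(1+|x|)^\beta$ for some $\beta<1$. The solution exists in the plane, and hence in $\mathbb R^3$.

## 1 Introduction

We consider the stationary incompressible Navier-Stokes equations in the whole space,
$$-\Delta\vec U+(\vec U\cdot\nabla)\vec U+\nabla P=0,\qquad \operatorname{div}\vec U=0. \tag{1}$$
The *Liouville problem* asks which behaviour at infinity forces $\vec U$ to be constant. Some condition is needed: Chamorro, Jarrín and Lemarié-Rieusset [6] begin with the solution $(x_1,x_2,-2x_3)$, which grows linearly.

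In $\mathbb R^3$, most results concern decaying solutions. Galdi [10] proved that $\vec U\in L^{9/2}$ implies $\vec U=0$, and [6] gives criteria in Lebesgue and Morrey spaces. Recently Wu [15] and Zhang [16] have reached vorticities in $L^{15/8}$.

For growing solutions, the example above and the Stokes system suggest that the threshold is linear growth. This is true for axisymmetric flows without swirl, by Pan and Li [14]. In the plane, bounded solutions are constant (Koch, Nadirashvili, Seregin and Šverák [12]). After Fuchs and Zhong [9], Bildhauer, Fuchs and Zhang [4] allowed the growth $|x|^\beta$ with $\beta<1/3$. Lei, Zhang and Zhao [13] allowed any sublinear growth, provided that the vorticity tends to zero. Our first theorem shows that this last hypothesis cannot be removed.

**Theorem 1.** *There exist $\beta<1$ and a smooth nonconstant solution of (1) in $\mathbb R^2$ with $|\vec U(x)|\le C(1+|x|)^\beta$.*

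**Theorem 2.** *The same statement holds in $\mathbb R^3$, and in every higher dimension.*

Let us say what we do not prove. Our solutions are unbounded, so the Liouville problems in $\mathbb R^3$ for bounded solutions and for a finite Dirichlet integral remain open. Our $\beta$ is close to $1$; by [4], the planar threshold lies in $[1/3,1)$.

We write $\vec U=(\partial_2\psi,-\partial_1\psi)$, so that (1) becomes
$$\Delta\psi=\omega,\qquad \Delta\omega=\vec U\cdot\nabla\omega. \tag{2}$$
Our solution is close to an Euler flow made of infinitely many concentric *generations*. In each one, a potential flow ends at a circular *front*, from which $2N$ straight jets run through almost stagnant fluid. The speed stays constant along the jets, which produces the sublinear growth. Far away the jets enter the faster potential flow of the next generation.

Viscosity is the obstacle. Vorticity has to come from infinity, and diffusion would erase the bands that carry it. We therefore send each incoming jet through a tree of saddle points, which cuts each of its bands out of a wider band carried by a jet of the next generation.

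The front is a heteroclinic solution in the spirit of [1], and a generation resembles the multiple-end solutions of [7]. We avoid closed streamlines because of the Prandtl-Batchelor principle [2]. As in the Euler flows of [8], $\omega$ is not a single-valued function of $\psi$.

Section 2 studies one generation. Section 3 joins the generations and proves the theorems. Section 4 contains the proofs of two technical lemmas.

## 2 The Liouville problem in the plane: one generation

### 2.1 The model front

Let $f\ge0$ be smooth on $[0,1]$, zero on $[0,t_*]$, and equal to a constant $f_1>0$ near $1$. Put $W(t)=\int_{|t|}^1f$ for $|t|\le1$, $W=0$ elsewhere, and $F=W'$. We call the lines $y=i\pi$ *rays*, the strips between them *sectors*, and their middle lines *bisectors*.

**Lemma 2.1.** *For a suitable $f$, the equation $\Delta\psi_0=F(\psi_0)$ has a solution with $|\psi_0|\le1$, odd about the rays and even about the bisectors, with the following properties. Let $\mathcal O=\{|\psi_0|<1\}$.*

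1. *In $\mathcal O$, $\partial_x\psi_0>0$ for $0<y<\pi$ and $\partial_y\psi_0>0$ for $|y|<\pi/2$. The* edge *$\partial\mathcal O$ is smooth, and $|\nabla\psi_0|\simeq\sqrt{1-|\psi_0|}$ near it.*
2. *For $x\ll0$, $\psi_0$ is the imaginary part of a holomorphic function of $e^{x+iy}$, and $\psi_0\sim a_0e^x\sin y$ with $a_0>0$.*
3. *As $x\to+\infty$, $\psi_0$ tends to a function $g(y)$ equal to $\pm1$ near the bisectors. For some $\gamma>0$, $|\partial_x\psi_0|\lesssim e^{-\gamma x}|\partial_y\psi_0|$, and the derivatives of $\partial_x\psi_0$ are $O(e^{-\gamma x})$ in $\mathcal O$.*

**Proof.** First take $W(0)=1/2$, $t_*$ close to $1$, and $W(t)\ge c(1-t)/(1-t_*)$ on $[t_*,1]$. Let $J=2\int_0^1\sqrt{2W}\approx2$. Consider $\int(v'^2/2+W(v))$ on an interval of length $2J$, for $0\le v\le1$ vanishing at the ends. If $\mu=2W(\max v)$, this energy is at least $2\int_0^1\sqrt{(2W-\mu)_+}+J\mu$.

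This bound exceeds $J$ for $0<\mu<1$. For $\mu\ge1/2$ use $2t_*\sqrt{1-\mu}>J(1-\mu)$. For $\mu\le1/2$, the first term is at least $J-(1.2\,t_*+C(1-t_*))\mu$. The minimizers are therefore $0$ and a function $g$ that equals $1$ on about half of the interval. We multiply $f$ by a constant to make the length $\pi$.

Now minimize $\int_{\mathbb R}\big[\int_0^\pi(|\nabla\psi|^2/2+W(\psi))\,dy-\pi W(0)\big]dx$ among functions $0\le\psi\le g$ that vanish for $y=0,\pi$ and join $0$ to $g$. Rearrangements make a minimizing sequence monotone in $x$, and symmetric decreasing about $y=\pi/2$. After translations it converges to a minimizer, whose limits at $\pm\infty$ are the two one-dimensional minimizers. We extend it by odd reflections. The strong maximum principle gives the strict monotonicity and point 2.

Near the edge, $1-\psi_0$ solves the obstacle problem. By [5, 11], at each free boundary point either the boundary is smooth, with the stated gradient bound, or the contact set is tangent to a line and has density zero. The first alternative is stable under uniform convergence. By monotonicity, the second can only occur if it occurs at the tip of $\{\psi_0=1\}$ on the bisector. There the positive harmonic function $\partial_x\psi_0$ would be at least $cr^{2/3}$ at distance $r$ ahead of the tip, although it is Lipschitz. So the edge is smooth.

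Finally, $\partial_x\psi_0$ solves the linearized equation in each half jet and vanishes on both sides. The limit operator $-\partial_y^2+F'(g)$ is strictly positive there, because $g'>0$ solves it and $g'(0)>0$. Hence $\partial_x\psi_0$ decays exponentially, and Hopf's lemma gives point 3. ∎

Let $L=\Delta-F'(\psi_0)$ in $\mathcal O$, with zero data on the edge. In the sector of index $i$ we perturb $F$ by *controls*:
$$F_a(t)=F(t)-\operatorname{sign}(t)\sum_l a_{il}\,g_l(|t|).$$
The $g_l\in C_0^\infty(t_0,t_*)$ are finitely many functions of mean zero, chosen in Lemma 2.2, and $t_0>0$. Fix $x_0$ with $|\psi_0|<t_0/4$ for $x\le-x_0+3$. Fix a cut-off $\chi_1(x)$ equal to $1$ for $x\le-x_0+1$ and to $0$ for $x\ge-x_0+2$.

**A comparison function.** Take a smooth field $V$, zero for $x\le-x_0$, with $V\cdot\nabla\psi_0\ge0$ everywhere and $V\cdot\nabla\psi_0\gtrsim\sqrt{1-|\psi_0|}$ for $x\ge-x_0+1$. For large $x$ let $V=(0,\pm(2-e^{-\gamma x/2}))$ on the jets. Let $\Xi(t)=-C_1(1-|t|)$ for $1-|t|\le\delta$, cut off to zero for $1-|t|\ge2\delta$. Put
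$$Z_0=V\cdot\nabla\psi_0+e^{-3\gamma x/4}\,\Xi(\psi_0)+\chi_1 .$$

The function $L(V\cdot\nabla\psi_0)$ is bounded, and for large $x$ it equals $-\frac{\gamma^2}4e^{-\gamma x/2}|\partial_y\psi_0|+O(e^{-3\gamma x/2})$. Where $1-|\psi_0|\le\delta$, the term in $\Xi$ contributes $-C_1e^{-3\gamma x/4}(f_1+O(\sqrt\delta))$. Choose $C_1$ large, then $\delta$ small. Then $Z_0>0$, and $LZ_0$ is negative near the edge and for large $x$.

Let $\chi$ be a periodic cut-off, compactly supported in $\mathcal O$ modulo periods, equal to $1$ on the remaining part of $\{x\ge-x_0\}$. For $\lambda$ large, $(L-\lambda\chi)Z_0\le0$ everywhere, and
$$(L-\lambda\chi)Z_0\le-c\big(e^{-3\gamma x/4}+e^{-\gamma x/2}|\nabla\psi_0|\big)\quad\text{for }x\ge-x_0. \tag{3}$$

Let $e_i\ge0$ be translates of an even bump, centred on the ray $i$ and supported where $\chi=1$. For bounded $\zeta,a,\mu$, the problem
$$L\varphi=(F_a-F)(\psi_0)+\sum\mu_ie_i+\lambda\chi(\varphi-\zeta) \tag{4}$$
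has exactly one bounded solution. For existence, note that the controls have mean zero, so they change $g$ into $g(y+\sigma_a(y))$ with $\sigma_a$ constant near each edge. Subtract the corresponding first-order term for large $x$, and use $\pm CZ_0$ as barriers.

For uniqueness, consider the supremum of $\varphi/Z_0$ for a homogeneous solution. The Phragmén-Lindelöf principle applies in $x\le-x_0$. It also applies in the jets, with the growing solution $x\partial_y\psi_0-(y-i\pi)\partial_x\psi_0$. So a positive supremum is approached for bounded $x$, and after translations in $y$ this contradicts (3).

**Three functionals.** If $W_a$ is the potential of $F_a$, the stress
$$S=\nabla\psi\otimes\nabla\psi-\big(\tfrac12|\nabla\psi|^2+W_a(\psi)\big)I$$
satisfies $\operatorname{div}S=(\Delta\psi-F_a(\psi))\nabla\psi$. Let $\dot S$ be its linearization in $(\varphi,a)$ at $(\psi_0,0)$.

Let $\vartheta_i(y)$ be a symmetric partition of unity, equal to $1$ around the ray $i$ and varying only close to the bisectors. Let $e(x)$ be a bump of integral $1$, placed where $\psi_0=\pm1$ on the support of $\vartheta_i'$. Let $\varkappa$ be an even Schwartz function whose Fourier transform is supported in $(-1,1)$ and equals $1$ on $[-\frac12,\frac12]$. Define
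$$T_i=\int_{i\pi<y<(i+1)\pi}\dot S_{yy}\,\vartheta_{i+1}',\qquad m_i=\int(y-i\pi)\,\dot S_{xx}\,\vartheta_i\,e,\qquad \ell_i=\int\varphi(-x_0,y)\,\varkappa(y-i\pi)\,dy.$$
Let $\pi_0$ be a convolution on sequences whose smooth even symbol vanishes exactly on the frequencies $e^{i\pi\kappa}$ with $|\kappa|\le\xi_0$.

**Lemma 2.2.** *The $g_l$ and $\xi_0\in(0,1/2)$ can be chosen so that*
$$\mathcal A(\zeta,a,\mu,\sigma,\sigma')=\big((\varphi-\zeta)|_{\operatorname{supp}\chi},\ T,\ m+\pi_0\sigma,\ \ell+\pi_0\sigma'\big)$$
*has a right inverse $\mathcal R$ that is bounded in the supremum norms and commutes with $y\mapsto y+2\pi$ and $y\mapsto-y$.*

The proof is postponed to Section 4.1.

### 2.2 The front in the plane

Let $N$ be a large even integer. Every $o(\cdot)$ refers to $N\to\infty$ and is uniform in the data. We set
$$\Lambda=N^A,\qquad X=N\Lambda,\qquad \rho=(\log N)^{-4},\qquad \eta=\Lambda^{-150}.$$
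In factors $N^C$ the exponent is absolute, and $A$ is fixed so that all of them are at most $\Lambda^{1/1000}$. Every stream function and vorticity is odd under $z\mapsto\bar z$.

We transfer the model by $z=Ne^{(x+iy)/N}$, so there are $2N$ rays. We also write
$$r=|z|/X,\qquad s=r^N,\qquad \varpi=\min(1,r^{N/2}),\qquad w_0=\alpha\Lambda^{1/2}(z/X)^N,\qquad b=|w_0'|=\alpha\Lambda^{-1/2}r^{N-1}.$$
Here $\alpha^2=3\pi T_0/16$ and $T_0=2\int_0^1\sqrt{2W}$. Let $\mathcal C$ be the circle $s=\Lambda^{5/4}$, and $\mathcal D$ the disc that it bounds.

Let $n=\lceil\rho^{-11}\rceil$. The *profile* of a sector is the sum of three step functions of the level $t$:

- the average $\bar F_a$ of $F_a$ over the intervals of length $1/n$;
- a *weak band*, equal to $-\Lambda^{-20}\operatorname{sign}t$ for $1<|t|<2$;
- an *old part*, with at most $n+2$ steps, supported in $|t|\le\Lambda^{-1}$ and bounded by $\rho^{10}$, whose integral is the same in all sectors up to the sign of $t$.

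At each level $t$ we fix an *admissible interval*, continuous in $t$ and in the profile. It contains the $\eta/2$-neighbourhood of the values of the profile on $[t-\eta/2,t+\eta/2]$. It lies in the $\eta$-neighbourhood of the convex hull of the values on $[t-\eta,t+\eta]$. There is one exception: on a *central strip*, contained in $|t|\le\Lambda^{-3}$, it may be as large as $[-\rho^{10},\rho^{10}]$. We say that $\omega$ is *admissible for* $\psi$ if $\omega(z)$ lies in the interval of the level $\psi(z)$.

Let $\|\upsilon\|_\infty\le\rho$ and $(\zeta,a,\mu,\sigma,\sigma')=\mathcal R\upsilon$. Let $u$ be harmonic for $x>-x_0$, with $|u|\le\Lambda^{-1/2}$ there. Our equation in $\mathcal D$ is
$$\Delta\hat\psi=\mathbf 1_{x>-x_0}\big(\omega-\Delta(\chi_1u)\big)+\mathcal G,\qquad \mathcal G=\sum\mu_ie_i+\lambda\chi(\hat\psi-\psi_0-\zeta), \tag{5}$$
and we put $\psi=\hat\psi+\chi_1u$.

**Lemma 2.3.** *There are functions $\psi^-<\psi^+$ on $\{s\le\Lambda^{3/2}\}$, continuous in the profiles, with the following properties.*

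1. *They are strict sub- and supersolutions of (5) in the sense of measures, for all admissible values of $\omega$.*
2. *For $r\le1/2$ they come from $\psi_0$, or from $g$ along the jets, by moving the level curves by $O(\rho)$ and adding $O(\rho\chi_1+\Lambda^{-16})$.*
3. *For $r\ge1/2$ each jet follows an almost straight smooth curve. Across it, both barriers are $O(\rho)$-displacements of one monotone profile, with slope $b+o(1)$ at the levels $\pm1$. Beyond the edges they equal $\operatorname{Im}w_0+\operatorname{sign}(\operatorname{Im}w_0)+O(N^C\varpi+\Lambda^{-16})$.*
4. *We have $\psi^+-\psi^-\lesssim\rho\Lambda^{-1/2}$ for $s\ge1$ and beyond the edges, and $\psi^+-\psi^-\simeq\rho\Lambda^{-1/2}$ on $\mathcal C$.*
5. *For $s\ge\Lambda^{9/8}$, $\Delta\psi^\pm$ differs from the profile evaluated at $\psi^\pm$ by a measure of mass $O(N^C\Lambda^{-3/4})$.*

The proof is postponed to Section 4.2. We put $\psi^a=(\psi^++\psi^-)/2$.

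For bounded $\omega$, let $\hat\psi$ solve (5) with the obstacles $\psi^-\le\hat\psi\le\psi^+$, and with data on $\mathcal C$ within $\Lambda^{-0.55}$ of $\psi^a$. This double obstacle problem has a unique solution, which depends continuously on the data. Its Laplacian is bounded, by the Lewy-Stampacchia inequality.

We now define a residual. Near the ray $i$ use Cartesian coordinates $(x_1,y_1)$, and put
$$X_i=\vartheta_i\cdot\big(-y_1h'(x_1),\,h(x_1)\big).$$
Here $h=x_1/N$ up to the bump $e$, and $h''=-e/N$ on its support. Afterwards $h$ is constant, and it is cut off on $[N^3,2N^3]$. So $X_i$ is a cut-off rotation near the front.

Let $\Phi_i=\int\mathcal G\,X_i\cdot\nabla\hat\psi$. Let $\mathfrak m_i=\int y_1S_{11}\vartheta_ie$, with $S$ computed from $\hat\psi$ and $\bar F_a$. Let $\Pi$ be a convolution with a smooth even symbol, equal to $1$ near $\kappa=0$ and supported in $|\kappa|<\xi_0$. For $0\le i<N$ put
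$$\Gamma_i=T_{i=0}+\sum_{l=1}^i\big(\Phi_l+(\Pi\mathfrak m)_l/N\big),$$
where $T_{i=0}$ is the first functional evaluated on the solution $\varphi$ of (4). Extend $\Gamma$ by reflection. Given a harmonic polynomial $\Sigma$ that is $o(\rho)$ on $x=-x_0$, define
$$\mathcal F=\big(\hat\psi-\psi_0-\zeta,\ \Gamma,\ \mathfrak m+\pi_0\sigma,\ \ell(\hat\psi-\psi_0-\Sigma)+\pi_0\sigma'\big).$$

**Proposition 2.1.** *Suppose that $\omega$ is admissible for $\psi$. Then the obstacles are not touched, and $\mathcal F=\upsilon+o(\rho)$.*

*If moreover $\mathcal F=0$, then $\mathcal G=0$. In that case $H=\hat\psi-\psi_0-\Sigma$ is harmonic for $x<-x_0$, has no harmonic of degree $\le\xi_0N$, and satisfies $\|H\|_{C^{1,1/2}(x=-x_0)}\le C_2\rho$.*

**Proof.** Near a point of contact with $\psi^+$, the function $\psi^+-\hat\psi\ge0$ would be strictly superharmonic with an interior zero. This is impossible, and the same holds for $\psi^-$.

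Take any sequence of data with $N\to\infty$, and rotate to any sector. By point 2 of Lemma 2.3, the functions $(\hat\psi-\psi_0)/\rho$ are bounded and their limits vanish on the edge. These limits solve (4) with the limits of the normalized data. By uniqueness, $\hat\psi-\psi_0=\varphi+o(\rho)$ uniformly on bounded ranges of $x$.

Moreover, $|\Delta(\hat\psi-\psi_0)|\lesssim\rho$ in $\mathcal O$, except in a strip of width $O(\rho)$ along the edge. In that strip and outside $\mathcal O$ we have $|\hat\psi-\psi_0|\lesssim\rho^2$. Caccioppoli's inequality gives $\int|\nabla(\hat\psi-\psi_0)|^2\lesssim\rho^2$ in each sector, up to any fixed $x$. So the stress equals its linearization up to $o(\rho)$ in the integrals that we use. This treats all components of $\mathcal F$ except $\Gamma$.

Test the identity for $\operatorname{div}S$ with $X_i$. The difference $\Delta\hat\psi-\mathcal G-\bar F_a(\hat\psi)$ is $O(\Lambda^{-1/2})$, except in two places. One is a set of thin strips, of width $O(\Lambda^{-1})$. The other is $\{|\hat\psi|\ge1-\eta\}$, where $|\nabla\hat\psi|\lesssim\Lambda^{-8}$. Its contribution is therefore $O(N^{-2})$.

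Where $\vartheta_i=1$, the symmetric gradient of $X_i$ has the single entry $-y_1h''$. The final cut-off of $h$ contributes $O(N^{-3})$. Hence
$$\Phi_i=\mathcal T_i-\mathcal T_{i-1}-\mathfrak m_i/N+O(N^{-2}),$$
where the bisector terms satisfy $\mathcal T_i=\text{const}+T_i+o(\rho)$. The partial sums of $(1-\Pi)\mathfrak m$ are $O(\rho)$, because the symbol of $1-\Pi$ vanishes near $0$. Summing gives $\Gamma_i=T_i+o(\rho)$.

Suppose now that $\mathcal F=0$. Then $\zeta=\hat\psi-\psi_0$ and $\Pi\mathfrak m=0$, so $\Phi_i=0$ for $0<i<N$. Since $\int e_iX_i\cdot\nabla\hat\psi\ne0$, these $\mu_i$ vanish. Symmetry gives the others, including $\mu_0=\mu_N=0$. The last component of $\mathcal F$ and interior estimates give the claims on $H$. ∎

**Lemma 2.4.** *Suppose that $\omega$ is admissible for $\psi$ and $\mathcal G=0$. In each sector, away from $\mathcal C$, the set $\{|\psi|=t\}$ is one regular open arc, for $t_0/4\le t\le1+2\eta$ and for $3/2\le t\le10$. For $x\ge-x_0$, the lower level sets are graphs over the rays.*

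**Proof.** The gradient of $\psi$ is log-Lipschitz, so it is within $\rho^{1/2}|\log\rho|$ of the gradient of the barriers. This settles the levels in the jets, except near the edge where $b\le1$.

The levels $3/2\le t\le10$ only occur where $b\gtrsim\Lambda^{-1}$. If $b\le1$ they lie at distance $\gtrsim1/b$ from the edges. There, points 3 and 4 of Lemma 2.3 and interior estimates give $\nabla\psi=\nabla\operatorname{Im}w_0+o(b)$.

Now take a small ball of fixed radius, centred on a positive edge, with $b\le1$. Let $\mathcal K$ be the cone of half-angle $\pi/3$ around the normal pointing into $\{\psi^a\ge1\}$.

Outside a strip of width $\rho^{1/3}$ around the edge of $\psi^a$, the function $\psi$ increases in the directions of $\mathcal K$. On the side of the jet, this follows from the gradient estimate. On the other side, nondegeneracy gives $\psi\ge1-\eta$, and then $\Delta\psi=-\Lambda^{-20}(1+o(1))$. So $v=\psi-1$ is a positive function that vanishes on a smooth curve, up to an error $O(\rho\sup v)$. Hopf's lemma and interior estimates give the monotonicity.

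For small $h\in\mathcal K$ put $D=\psi(z)-\psi(z+h)-3\eta$. The profile is nondecreasing near the level $1$, so $\Delta D\ge-2\eta$ on $\{D>0\}$. This set lies in a strip of width $O(\rho^{1/3})$. Therefore $D\le C\eta+e^{-c\rho^{-1/3}}\lesssim\eta$ in half of the ball.

If $|\psi(z)-1|\le2\eta$, it follows that $\psi\ge1-C\eta$ on $z+\mathcal K$, where also $\Delta\psi\le-\Lambda^{-20}/2$. At distance $d$ along the axis of the cone we get $\psi\ge1-C\eta+c\Lambda^{-20}d^{3/2}$. Take $d=\Lambda^{-60}$. The Taylor remainder is $O(d^2|\log d|)$, so the normal derivative at $z$ is positive. If $\psi(z)<1-2\eta$, the same argument applies with the level $\psi(z)$ in place of $1$. ∎

## 3 The Liouville problem in the plane: infinitely many generations

Generation $j$ has $N_j$ as its integer, $\delta_j$ as its unit of length, and $q_j$ as its unit for $\psi$. Its unit of vorticity is $\Omega_j=q_j/\delta_j^2$, and its front has radius $R_j=N_j\delta_j$. The rays of odd index carry incoming jets, so no incoming jet lies on the axis of symmetry.

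### 3.1 The junction between two generations

We work in the units of generation $j$, and a prime refers to generation $j+1$. Fix a small absolute $\theta>0$, and then an odd integer $p\ge100A/(\theta\xi_0)$.

Let $k$ be the largest odd integer $\le N^\theta$, and put $K=k^{1/8}$. Let $m$ be the least even integer with $2^m\ge2n+10$, so that $100^{m^2}=N^{o(1)}$. Define
$$w=\Lambda^{15/8}\big(w_0/\Lambda^{15/8}\big)^k,\qquad D_l=100^{m(l-1)}K\Lambda^2k^{-2},$$
$$P_l(v)=v-\frac{v^3}{3D_l^2},\qquad \mathsf P=P_m\circ\dots\circ P_1 .$$

The critical points of $\mathsf P$ are the points where $P_{l-1}\circ\dots\circ P_1=\pm D_l$. They are simple, and their critical values are real. Follow a nodal line of $\operatorname{Im}\mathsf P(w)$ outward. It meets one saddle for each $l$. At a saddle an incoming line splits into two incoming lines, with an outgoing line between them. So each incoming line is the root of a binary tree with $2^m$ incoming *leaves*.

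The ratios $D_{l+1}/D_l$ are large. Hence the Hessian of $\mathsf P(w(z))$ at each saddle has size at least $KN^{-o(1)}$. Also, for $|\mathsf P|\ge K^{1/2}D_m$, $\mathsf P(w)$ equals its leading monomial times $1+o(1)$. This monomial has a positive coefficient and degree $3^mkN$.

We set $N'=p\,3^mkN$. We choose $\delta'$ so that the monomial has modulus $KD_m$ on the circle $x'=-x_0$, and we put $q'=KD_m(\rho')^{-1-\xi_0/4}$. Returning to the original units,
$$N_{j+1}\ge N_j^{1+\theta},\qquad R_{j+1}\sim\Lambda_jR_j,\qquad \Lambda_j^{1.9}\le\frac{q_{j+1}}{q_j}\le\Lambda_j^{2.1},\qquad \frac{\Omega_{j+1}}{\Omega_j}=k_j^{1/4}N_j^{o(1)}. \tag{6}$$
The *junction* is the annulus between $\mathcal C$ and $x'=-x_0$. In it, $s\lesssim\Lambda^{11/8}$.

**The levels of the saddles.** The old part of generation $j+1$ will consist of the bands $\bar F_a$ and the weak bands of generation $j$. Each incoming jet of generation $j$ also has a *central value*, which is its intended vorticity for $|\psi|<3q_{j-2}$.

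At the levels $|\psi|<3q_{j-1}$, this jet thus has a step profile made of its old part and its central value. We divide this range into $2^m$ intervals on which the profile is constant. The division points are nonzero, and they are $q_{j-2}/n$-separated from each other and from $0$.

We assign the division points to the saddles of the tree of this jet, as in a binary search tree. The streamlines of each interval then come from one leaf. That leaf becomes an incoming jet of generation $j+1$, and we take the value of the interval as its central value. All other saddles get the level $0$, and all other central values are $0$.

**The stream function.** Suppose that we are given:

- a function $\psi=\psi_j$ from Section 2.2, with its vorticity $\omega$;
- a bounded function $\omega^*$ on the junction, with $\|\omega^*\|_{L^1}\le\Lambda^{2/5}$, where also $\|\omega\|_{L^1(s\ge\Lambda^{9/8})}\le\Lambda^{2/5}$;
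- a harmonic function $H'$ with the properties in Proposition 2.1 for $N'$.

Let $\chi_2$ equal $1$ for $s\le\Lambda^{9/8}$ and $0$ for $s\ge2\Lambda^{9/8}$. Put $v=\psi-\operatorname{Im}w_0$, which is $O(N^C)$. With $G$ the fundamental solution of $\Delta$, define
$$u=\chi_2v+G*\big[(1-\chi_2)\omega+\omega^*-2\nabla\chi_2\cdot\nabla v-v\Delta\chi_2\big].$$
Then $|u|\le N^C\Lambda^{2/5}$. For $s\ge3\Lambda^{9/8}$, $\nabla u$ is log-Lipschitz and $|\nabla u|\le N^C\Lambda^{1/5}$.

Let $E$ be the harmonic polynomial of degree $\le8N$ for which $\operatorname{Im}w_0+u+E-\psi^a$ has no harmonic of degree $\le8N$ on $\mathcal C$. In the junction, $|E|\le N^C\Lambda^{7/5}$. We put
$$\Sigma=\operatorname{Im}\big(w_0+\mathsf P(w)\big)+E+E^*,\qquad \Psi=u+\Sigma+q'(\psi_0'+H').$$

The harmonic polynomial $E^*$ is chosen so that, at each saddle $z_\nu$ of $\mathsf P(w)$, $\nabla\Psi(z_\nu)=0$ and $\Psi(z_\nu)$ is the assigned level. We obtain it by Hermite interpolation with the squares of $Q(z)/\big((z-z_\nu)Q'(z_\nu)\big)$, where $Q=w\mathsf P'(w)$. The data to be corrected are $O(\Lambda^{15/8})$, because the choice of $p$ makes $\psi_0'$ and $H'$ negligible at the saddles. Hence
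$$|E^*|\le N^C\Lambda^{-1/8}\big(|w|+|\mathsf P(w)|\big).$$
In the units of generation $j+1$, $u$ and $\Sigma$ satisfy the hypotheses of Section 2.2.

**Lemma 3.1.** *In the junction, the only critical points of $\Psi$ with $|\Psi|\le10$ lie in $\Lambda^{-300}$-neighbourhoods of the $z_\nu$. Outside these neighbourhoods, the level sets with $|\Psi|\le10$ are open arcs that follow the old rays and the trees, or new nodal lines of this kind. Each leaf ends on an incoming ray of generation $j+1$. The set $\{|\Psi|\le10\}$ has area at most $N^C\Lambda^{1/4}$.*

*If moreover $\omega$ and $\omega^*$ are admissible for $\psi$ and $\Psi$ near $\mathcal C$, and $\mathcal G=0$, then $|\Psi-\psi^a|<\Lambda^{-0.55}$ on $\mathcal C$.*

**Proof.** We distinguish three regions.

*Where $|w|\le D_1\Lambda^{-1/16}$.* Here $\Psi$ is $\operatorname{Im}(w_0+w)$ up to a relative $C^1$ error $N^C\Lambda^{-1/8}$. Since $k$ is odd, the rays are nodal lines without saddles. The saddles of $w_0+w$ have levels of modulus at least $c\Lambda^{15/8}/k$.

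*From there up to $|\mathsf P|=K^{1/2}D_m$.* Here the main term is $\operatorname{Im}\mathsf P(w)$. At distance $d\ge\Lambda^{-300}$ from $z_\nu$ we have $|\nabla u-\nabla u(z_\nu)|\lesssim d\log N$, which is much smaller than $KN^{-o(1)}d$. The harmonic errors are relatively small as well. So the level sets are those of a nondegenerate saddle at the assigned level.

*Beyond.* In the new units, the main term is $(\rho')^{1+\xi_0/4}e^{(x+x_0)/p}\sin(y/p)+\psi_0$. As $p$ is odd, the situation is that of the first region. The spectral gap gives $|H'|+|\nabla H'|\lesssim\rho'e^{\xi_0x/2}$. By Young's inequality, this is $o\big((\rho')^{1+\xi_0/4}e^{x/p}+e^x\big)$.

The area bound follows from these gradient estimates.

For the last claim, only the harmonics of degree $>8N$ of $u$ and of $\psi^a-\operatorname{Im}w_0$ matter. Consider the annulus $2\Lambda^{9/8}<s<c\Lambda^{11/8}$. There the jets have thickness $O(1/b)$, and the normal derivative of the stream function varies across a jet by $O(b^{-1}\log N)$. The profile has integral zero across the jet. So the vorticity has total $O(b^{-3}\log N)$ and first moment $O(b^{-2})$ on each cross-section.

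The Newtonian potential of this vorticity is therefore $O(N^C\Lambda^{-3/4})$. Within distance $1$ of $\mathcal C$ we use instead that its mass is $O(N/b)$. What remains of $u$ is harmonic in the annulus and bounded by $N^C\Lambda^{2/5}$. Its harmonics of degree $>8N$ gain a factor $\Lambda^{-1}$ on $\mathcal C$, which gives $N^C\Lambda^{-0.6}$. The same argument applies to $\psi^a$, by point 5 of Lemma 2.3. ∎

Each component of $\{\pm\Psi>t_0/2\}$ meets $\mathcal C$ in at most one sector. We give it the bands $\bar F_a$ and the weak band of that sector. If it meets none, we give it those with $a=0$. This defines the profile in the junction, and the old parts of the sectors of generation $j+1$.

In the junction and in generation $j+1$, the central strip is $|\psi|\le5q_{j-1}$. For $|\psi|\le4q_{j-1}$ its admissible interval is $[-C\Omega_{j-1},C\Omega_{j-1}]$. All this is compatible with Section 2.2, by (6). For $j=1$ the old parts and central values are zero, and we set $q_0=q_1\Lambda_1^{-2}$ and $q_{-1}=q_1\Lambda_1^{-4}$. Inside the first front the admissible interval is $[-\eta,\eta]$.

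### 3.2 Transport of the vorticity

**Lemma 3.2.** *Let $\Delta\omega=\vec U\cdot\nabla\omega$ in a disc or annulus of radius $R$, with $\psi\in C^1$, $|\vec U|\le U_0$ and $|\omega|\le M$. Let $B$ be a component of $\{t_1<\psi<t_2\}$, and let $Q\ge2+U_0R/d+M/\delta$. Assume that:*

- *the level curves in $\overline B$ with levels within $d$ of $t_1$ or $t_2$ are regular arcs that end transversally on the boundary;*
- *$\omega\le v$ where the fluid enters $B$;*
- *where the fluid leaves $B$, either $\omega\le v$, or the outward radial velocity is at least $U_0/Q$ in a collar of width $R/Q$.*

*If $d\ge Q^{20}$ and $Q$ is large, then $\omega\le v+\delta$ in $B\cap\{t_1+d\le\psi\le t_2-d\}$, outside the collars.*

**Proof.** In a collar, $M\exp(-U_0\operatorname{dist}(z,\text{exit})/2Q)$ is a supersolution, and it is exponentially small at the inner end of the collar. Cut it off there, and correct the error by solving the equation with that error as source. The correction is exponentially small, since $L^\infty$ estimates do not depend on a divergence-free drift. Subtracting twice this function from $\omega-v$ and taking the positive part gives a subsolution $\Theta\ge0$ in $B$. It vanishes at all entrances and exits. It is enough to show $\Theta\le\delta/2$.

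Let $\zeta_0(\psi)$ vanish at $t_1,t_2$ and equal $1$ on $[t_1+d/2,t_2-d/2]$. Testing with $\zeta_0^2\Theta$ removes the drift and gives $\int\zeta_0^2|\nabla\Theta|^2\lesssim M^2Q^2$.

Suppose that $\Theta>\delta/2$ at a point with $t_1+d\le\psi\le t_2-d$. By the maximum principle, a path on which $\Theta>\delta/2$ joins it to one of the two extreme levels, say $t_1$. This path crosses a tube of open streamlines with levels in $[t_1+d/2,t_1+d]$, and separates the entrance of the tube from its exit.

On the upstream part of the tube, test with $\zeta_1(\psi)(\delta/2-\Theta)_+$, where $\zeta_1$ is a bump on this range of levels. The drift term equals $\frac18\delta^2\int\zeta_1\simeq\delta^2d$. The diffusion term is $O(M^2Q^2)$. So $d\lesssim Q^4$, a contradiction. ∎

### 3.3 Proof of Theorem 1

Take $\delta_1=1$, $N_1$ large, and then $q_1$ large. If $\theta$ is small enough, (6) gives
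$$q_{j-2}\ge\Lambda_{j+1}^{7000}\quad\text{for all }j. \tag{7}$$
We fix $J$ and solve (2) on the first $J$ generations.

**Step 1: a fixed point.** The unknowns are the $\upsilon_j$, the vorticities $\omega_j$ and $\omega_j^*$, the functions $H_{j+1}$, and the deviations $g_j$ of the data on $\mathcal C_j$ from $\psi_j^a$. They range over the closed convex sets given by the bounds stated above, with the $L^2$ topology for the vorticities. We take $g_J=0$. The unknown $\omega_0^*$ lives inside the first front; for the first generation, $u$ is its potential and $\Sigma=0$.

From these unknowns we compute $\psi_1,\Psi_1,\psi_2,\dots,\psi_J$ in turn, and glue them into a function $\psi$ by a partition of unity. Let $\mathcal C_j^+$ be the circle $s=2\Lambda_j^{5/4}$ for $j<J$, and the circle $s=\Lambda_J^{9/8}$ for $j=J$.

We solve $\Delta\omega=\vec U\cdot\nabla\omega$ inside $\mathcal C_J^+$, and extend $\omega$ by zero. The boundary data are the profiles and central values evaluated at $\psi$, with their jumps smoothed over a relative width $\Lambda_J^{-200}$.

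The new unknowns are defined as follows.

- The new $\omega_j$ and $\omega_j^*$ are the projections of $\omega$ on the admissible intervals for $\psi_j$ and $\Psi_j$. They satisfy the $L^1$ bounds, by Lemmas 2.3 and 3.1.
- The new $\upsilon_j$ is $\upsilon_j-\mathcal F_j$, retracted onto the ball of radius $\rho_j$.
- The new $H_j$ is the harmonic extension of $\hat\psi_j-\psi_0-\Sigma$ from $x=-x_0$. We remove its low harmonics and retract it onto its ball.
- The new $g_j$ is $\Psi_j-\psi_j^a$, truncated at $\pm\Lambda_j^{-0.55}$.

This map is continuous. It is compact by elliptic regularity; note that the first component of $\upsilon-\mathcal F$ is $\varphi-(\hat\psi-\psi_0)$. Schauder's theorem gives a fixed point.

At the fixed point the vorticities are admissible. Proposition 2.1 gives $\upsilon_j-\mathcal F_j=o(\rho_j)$, so the retraction is inactive and $\mathcal F_j=0$. Hence $\mathcal G_j=0$, and $H_j$ is unmodified. This means that $\psi_{j+1}=\Psi_j$ for $x'\le-x_0$.

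By Lemma 3.1, $g_j$ is not truncated. So $\psi_j$ and $\Psi_j$ have the same Laplacian in $\mathcal D_j$ and the same boundary values, and they coincide. Thus all the pieces agree, and $\Delta\psi$ is the projection of $\omega$. It remains to show that this projection changes nothing.

**Step 2: the vorticity is admissible.** Let $\epsilon_j=4\sum_{i\ge j}\Lambda_i^{-200}$. We say that $\omega$ *follows* a profile if it lies within $\epsilon_j\Omega_1$ of the convex hull of the values taken at levels within $\epsilon_j|\psi|$ of $\psi$. We prove three statements by descending induction on $j$.

- $(a_j)$ Where the fluid enters through $\mathcal C_j^+$, $\omega$ follows the profile, including the central value.
- $(b_j)$ Inside $\mathcal C_j^+$, $|\omega|\lesssim\Omega_j$.
- $(c_j)$ Inside $\mathcal C_j^+$ and outside the exit collars, $\omega$ follows the profile where $|\psi|\ge4q_{j-2}$, and $|\omega|\lesssim\Omega_{j-2}$ elsewhere.

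For $j=J$, the first two hold by the choice of data and the maximum principle.

We apply Lemma 3.2 to $\pm\omega$ with $Q=\Lambda_{j+1}^{300}$. Condition (7) gives $d\ge Q^{20}$. Lemmas 2.4 and 3.1 give the required open arcs, and the jets cross the circles transversally.

Given $(a_j)$ and $(b_j)$, apply the lemma to each band of the profile, to a thin interval around each jump, and to $|\psi|<7q_{j-2}$. The profiles were assigned by connected components, so each component has the right value at its entrances. This proves $(c_j)$ at the levels of generations $j-1$ and $j$.

Now assume $(a_{j+1})$ and $(b_{j+1})$. The lemma applied to $|\psi|<t_0q_{j+1}/2$ gives $(b_j)$. Statement $(c_{j+1})$ gives $(a_j)$ at the levels $|\psi|\ge4q_{j-1}$.

For the lower levels, work in the annulus between $\mathcal C_{j+1}^+$ and a circle slightly inside $\mathcal C_j^+$. Each of the $2^m$ intervals of an incoming jet defines a tube whose only entrance is its leaf. There the central value is the required one. A thin interval around a division point contains one saddle. Its only entrances are the two adjacent leaves, because the saddles on the outgoing line have level $0$. The levels between $3q_{j-1}$ and $4q_{j-1}$ come from the two extreme leaves, with value $0$. Lemma 3.2 now gives $(a_j)$.

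The errors $\epsilon_j$ are far below the tolerances $\eta$. So $\omega$ is admissible inside $\mathcal C_J^+$, and (2) holds there.

**Step 3: the limit.** The bounds on $\psi$ and $\omega$ on each fixed disc do not depend on $J$. By elliptic regularity, a subsequence converges as $J\to\infty$ to a smooth solution of (2) in $\mathbb R^2$. Its vorticity is close to $-f_1\Omega_1$ on a band of the first generation, so $\vec U$ is not constant. The pressure is recovered from (1).

Lemma 2.3 and the construction of $\Psi_j$ give
$$|\vec U|\lesssim q_j/\delta_j\quad\text{for }R_j/4\le|z|\le R_{j+1}/4 .$$
Now $q_j/\delta_j=R_j\Omega_j/N_j$. By (6), $\Omega_j\lesssim N_j^{1/2}$ and $R_j\lesssim N_j^{2A/\theta}$. Therefore $|\vec U(z)|\lesssim(1+|z|)^\beta$ with $\beta=1-\theta/(4A)$. ∎

### 3.4 Proof of Theorem 2

Extend the solution of Theorem 1 independently of the additional variables, with zero additional components. ∎

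## 4 Appendix

### 4.1 Proof of Lemma 2.2

We use Bloch functions, with $\varphi(x,y+\pi)=e^{i\pi\kappa}\varphi(x,y)$ and $\kappa\in\mathbb R/2\mathbb Z$.

**Claim.** *Let $\varphi^*$ be a Bloch solution of $L\varphi^*=0$. Suppose that it is bounded, or, if $\kappa=0$, bounded for $x\ge0$ and $O(|x|)$ for $x\le0$. Suppose that $\int\varphi^*h(|\psi_0|)=0$ over a sector for every $h\in C_0^\infty(0,t_*)$ of mean zero. Then $\varphi^*$ is a multiple of $\partial_y\psi_0$.*

Along each jet, $\varphi^*$ converges exponentially to a multiple of $g'$. So these integrals converge when we integrate first in $y$.

Where $|\psi_0|<t_*$, use the conformal coordinate $Z=\sigma+it$ with $t=\psi_0$, normalized by $Z\sim a_0e^{x+iy}$. Write $\varphi^*dx\,dy=G(\sigma,t)\,d\sigma\,dt$. The hypothesis says that $I(t)=\int G\,d\sigma$ is constant, after subtraction of the limits of $G$ at $\sigma=\pm\infty$. The contribution of $|\sigma|\ge\sigma_0$ is smooth up to $t=0$.

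*Suppose that $\kappa\notin\mathbb Z$ and $\varphi^*\neq0$.* The leading term of $\varphi^*$ at $x=-\infty$ is a multiple of $Z^\nu$ or $\bar Z^\nu$, with $\nu\notin\mathbb Z$. The leading term of $G$ is this divided by $|Z|^2$. We have
$$\int_{\mathbb R}\frac{(\sigma+it)^{\nu-1}}{\sigma-it}\,d\sigma=2\pi i\,(2it)^{\nu-1}.$$
This holds for $\nu<1$, and by analytic continuation for all $\nu$ after enough differentiations in $t$. So a derivative of $I$ is unbounded at $0$, a contradiction.

*Suppose that $\kappa\in\mathbb Z$.* We split $\varphi^*$ according to parity.

If it is odd about the bisectors, compare it with the positive solution $\partial_y\psi_0$ in $|y|<\pi/2$. The cut-off argument of [3] shows that it is a multiple of $\partial_y\psi_0$.

If it is even about the bisectors and odd about the rays, the same argument makes it a multiple of $\partial_x\psi_0$. But $\int\partial_x\psi_0\,h(\psi_0)$ is a nonzero multiple of $\int t\,h(t)\,dt$, so this multiple is zero.

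If it is even about both, then $G$ is even in $t$. The leading terms $\log|Z|$ and $1$ make $I$ unbounded. A leading term $\operatorname{Re}Z^\nu$ with $\nu\ge2$ even contributes a nonzero multiple of $t^{\nu-1}$, by the same formula. In $I^{(\nu-1)}(0+)$ all the other terms contribute zero, by parity. The claim is proved.

**Surjectivity.** For fixed $\kappa$, the map $\zeta\mapsto\varphi-\zeta$ is Fredholm. By Green's formula, the cokernel of $(\zeta,a)\mapsto\varphi-\zeta$ consists of bounded solutions $\varphi^*$ orthogonal to the controls. If we add the component $\ell$ at $\kappa=0$, linear growth at $-\infty$ is also allowed.

By the claim, finitely many controls remove this cokernel, except for $\partial_y\psi_0$ at $\kappa=1$. The unknown $\mu$ removes that one, since $\int e_i\partial_y\psi_0\ne0$.

The linearized stress identity reads
$$T_i-T_{i-1}=\int\vartheta_i\,\partial_y\psi_0\,\Big(\sum\mu_le_l+\lambda\chi(\varphi-\zeta)\Big).$$
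For $\kappa\ne1$ we have $T_i\ne T_{i-1}$ unless $T=0$. So we prescribe $T$ through $\mu$, and then solve for $(\zeta,a)$.

For $\kappa=1$ we use the solutions $\partial_x\psi_0$ and $\partial_y\psi_0$. They satisfy $T(\partial_x\psi_0)=W(0)$, $T(\partial_y\psi_0)=0$ and $m(\partial_y\psi_0)\ne0$. So we can prescribe both $T$ and $m$.

Surjectivity is an open condition in $\kappa$, and the criterion in terms of $\varphi^*$ does not involve $\chi$, $\lambda$ or $x_0$. By compactness, one finite family of controls works for all $\kappa$. For $\xi_0$ small we can also prescribe $\ell$ for $|\kappa|\le\xi_0$, and $m$ for $|\kappa-1|\le\xi_0$. At the other frequencies, $\sigma'$ and $\sigma$ do so.

Thus the symbol $\mathcal A(\kappa)$ is onto for all $\kappa$. It is continuous, and smooth on $[0,2]$; the only singularity is the multiplier $|\kappa|$ of the half-plane $x<-x_0$. Hence $\mathcal A^*(\mathcal A\mathcal A^*)^{-1}$ has Fourier coefficients $O(i^{-2})$. Convolution with them is bounded on uniformly local $L^2$ data. It is bounded in the supremum norms, because $\zeta$ is $\varphi$ minus the first datum. Averaging with its reflection gives $\mathcal R$. ∎

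### 4.2 Proof of Lemma 2.3

We construct $\psi^+$; the function $\psi^-$ is obtained by reversing the signs. We build a function $\tilde\psi$ and put
$$\psi^+=\tilde\psi+\Lambda^{-16}\big(2-|z|^2/(4X^2)\big).$$
The added term lifts the edges above the tolerance $\eta$. Its Laplacian dominates the weak band and all errors of size $\Lambda^{-20}$.

**Step 1: near the front.** Let $\psi^\sigma(x,y)=\psi_0(x,y+\sigma_a(y))$, with $\sigma_a$ cut off for bounded $x$. Then $\Delta\psi^\sigma-F_a(\psi^\sigma)=O(\rho e^{-\gamma x})$, because this expression vanishes when $\psi_0$ is replaced by $g$. For $t=M\rho$ put
$$\tilde\psi=\big(\mathrm{id}+te^{-3\gamma x/4}\Xi\big)\circ\psi^\sigma(\,\cdot+tV)+t\chi_1 .$$

Its first variation in $t$ is $Z_0$. For $M$ large, the margin (3) absorbs the terms in $\zeta$ and $\mu$, the error above, and the quadratic terms. Define $x_*$ by $e^{-\gamma x_*}=\rho^3$. For $x\le2x_*$ the margin is at least $\rho^6$. So it also absorbs the steps, the old part, $u$, and the distortion of the polar coordinates.

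**Step 2: a linear problem for the jets.** On the ray $i$, orient $y_1$ so that $\operatorname{Im}w_0$ increases. Let $T_i^0=T_0+O(\rho)$ be the integral of the squared slope across the one-dimensional jet. For displacements $H_i$, let $\varphi$ be bounded, harmonic in the sectors, and equal to $bH_i$ on the rays. Put
$$\mathcal LH=-T_i^0H_i''-b\,[\partial_{y_1}\varphi],$$
where the bracket is the jump across the ray.

We say that a function has *size* $\mathfrak s(r)$ if it and any fixed number of its derivatives in $z/X$ are bounded by $N^C\mathfrak s(r)$ for $s\le\Lambda^2$. Suppose that we add data of size $\varpi$ to the two traces of $\varphi$, and prescribe $\mathcal LH$ of size $\Lambda^{-3/2}(1+s)$. We claim that there is a solution with $H(0)=0$, with $H$ of size $\Lambda^{1/2}/(1+s)$ and $\varphi$ of size $\varpi$, up to a fixed loss of derivatives.

Cut off the data for large $s$, and write $H=\Lambda^{1/2}h$. In the variable $z/X$, the problem is the Euler-Lagrange equation of
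$$\sum_i\frac{T_i^0}N\int h_i'^2\,dr+\int|\nabla\varphi|^2,\qquad \varphi=\alpha r^{N-1}h_i\ \text{on the rays}.$$
It is coercive, with constants polynomial in $N$. The pair $\big((r\partial_r+N-1)h,\ r\partial_r\varphi\big)$ solves the same problem with an additional source $O(N)h''$, which lies in the dual space. Induction, the trace theorem and the maximum principle give the claim.

We also need a function $Z\simeq1/(1+s)$, the same on all rays, with $Z(0)=1$ and $\mathcal LZ\ge0$. Put $\xi=\log s$ and $\Theta=sZ/r$. Mapping a sector onto a half-plane gives
$$\Lambda^2r^2\mathcal LZ=-T_i^0\big(Z_{\xi\xi}-Z_\xi/N\big)+2\alpha^2s^2\,|D|\Theta,$$
where $|D|$ is the half-Laplacian acting on the even extension of $\Theta(s)$.

For $N=\infty$, $T_i^0=T_0$ and $Z=1/(1+s)$, partial fractions give
$$\pi s^2|D|\Theta=e^\xi\,\frac{\xi\cosh\xi-\sinh\xi}{\sinh^2\xi}.$$
The right side of the previous identity is then $T_0Z_{\xi\xi}\big(\frac32e^\xi\mathcal E(\xi)-1\big)$, where
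$$\mathcal E(\xi)=\frac{(\xi\cosh\xi-\sinh\xi)\cosh(\xi/2)}{4\sinh^3(\xi/2)}.$$

Write $\xi\cosh\xi-\sinh\xi=\int_0^\xi v\sinh v\,dv$, and use $2\tanh\frac v2\le v\le2\sinh\frac v2$. This gives $\frac23\le\mathcal E\le\frac23\cosh\frac\xi2$. Since $Z_{\xi\xi}$ has the sign of $\xi$, the expression is positive for $\xi\neq0$. Adding a small narrow bump $\mathfrak b$ at $\xi=0$ makes it $\gtrsim\min(1,s)$ everywhere.

This margin absorbs the variation of $T_i^0$ and the terms of order $1/N$. So we may take
$$Z=r\big((1+s)^{-1}+\mathfrak b\big)+(1-r)(1+s)^{-3}.$$
For small $s$ the last term has a concave profile and contributes with the right sign. Elsewhere its contribution is $O((1+|\xi|)/N)$.

**Step 3: along the jets.** Let $G(t)$, for $|t|\le1$, be the least admissible value at the levels in $t+[\Lambda^{-16},2\Lambda^{-16}]$. It is constant near $\pm1$, and $\int G=O(\Lambda^{-3})$. Put $\varepsilon=\Lambda^{-9/4}(1+s)$.

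Let $\nu$ be the signed distance to the curve $y_1=-H_i(x_1)$, and let $\kappa=\Delta\nu$ on this curve. On each side of the curve, solve
$$Y''+\kappa Y'=G(Y)-\varepsilon,$$
starting from the level $\pm1$ with slope $\beta_\pm$ and stopping at the level $0$. The thicknesses $d_\pm$ and the final slopes $m_\pm$ are smooth functions of $(\beta_\pm,\kappa,\varepsilon)$, even at $\beta_\pm=0$. Indeed, the equation has constant coefficients near the edge, and $Y$ can be taken as the variable elsewhere. Multiplying by $Y'$ gives
$$\tfrac12(m_-^2-m_+^2)=\tfrac12(\beta_-^2-\beta_+^2)-\kappa\int Y'^2-2\varepsilon+\int G. \tag{8}$$

We put $\tilde\psi=Y(\nu)$ between the edges, and $\tilde\psi=\pm1+\operatorname{Im}w_0+\varphi$ beyond them. Here $\varphi$ is harmonic in each straight sector and extended smoothly. With $t'=t(2-e^{-3\gamma x_*/4})$, we impose:

- (a) $\operatorname{Im}w_0+\varphi=0$ on the edges;
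- (b) $\beta_\pm$ equals the outer normal slope plus $\pm\Lambda^{-25}$;
- (c) $\frac12(m_-^2-m_+^2)=t'\mathcal LZ+\Lambda^{-10}$.

For $r\le1/2$ the outer field is exponentially small. We cut it off there, together with the term $\Lambda^{-25}$.

Start from $H=t'Z$, its function $\varphi$, and $\beta_\pm=b$. The residuals in (a), (b), (c) have sizes $\varpi$, $\Lambda^{-1}$ and $\Lambda^{-3/2}(1+s)$. By (8), the linear part of the system is the problem of Step 2.

Every other term gains a factor $\Lambda^{-1/2}$ in these sizes. This is because the edges move by $O(N^C\Lambda^{1/2}/(1+s))$ while the fields vary on the scale $\Lambda$, because $\int Y'^2=T_i^0+O(b)$ up to negligible terms, and because $d_\pm\lesssim(1+b)^{-1}$. After a fixed number of applications of Step 2, all residuals are below $\Lambda^{-60}$. A smooth correction of that size makes $\tilde\psi$ continuous. The maximum principle shows that beyond the edges $|\tilde\psi|\ge1-\Lambda^{-50}$.

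Conditions (b) and (c) make all the kinks of $\tilde\psi$ concave. Between the edges,
$$\Delta\tilde\psi=G(\tilde\psi)-\varepsilon+O\big(N^C(\Lambda^{-3}+b\Lambda^{-2})\big)<G(\tilde\psi),$$
since $b\Lambda^{-2}\lesssim s\Lambda^{-5/2}$. So $\psi^+$ is a strict supersolution.

Comparing the iterations for the two barriers gives
$$H^+-H^-=2t'Z+O\big(N^C\Lambda^{-1/4}/(1+s)\big),$$
and the corresponding estimate for $\varphi$. With the maximum principle beyond the edges, this gives $\psi^-<\psi^+$ and points 3 and 4. The main error in point 5 comes from $\varepsilon$, and has mass $O(N^C\Lambda\,\varepsilon/b)=O(N^C\Lambda^{-3/4})$.

**Step 4: gluing.** On $x_*\le x\le2x_*$, both constructions are displacements of the same one-dimensional jet. The displacement in Step 1 is $t(2-e^{-\gamma x/2})+O(e^{-\gamma x}+te^{-3\gamma x/4})$. The displacement in Step 3 is $t'+O(\rho^{10})$. The first is smaller at $x_*$ and larger at $2x_*$. We take the minimum of the two supersolutions on this range. This gives points 1 and 2. ∎
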